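# Profinite rigidity of hyperbolic free-by-cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic free-by-cyclic group is determined, among all free-by-cyclic groups, by its finite quotients. We also prove that the conjugacy class of an atoroidal element of $\mathrm{Out}(F_n)$ is determined by its action on the finite characteristic quotients of $F_n$. The proof combines a multivariable form of Ueki's arithmetic comparison of twisted Alexander polynomials with a new local–global theorem for virtually special groups.

## 1. Introduction

A *free-by-cyclic* group is a group $F_n\rtimes\mathbb Z$ with $2\le n<\infty$. It is hyperbolic exactly when its monodromy is atoroidal [Br]. Bridson and Reid [BR] asked whether free-by-cyclic groups are distinguished from one another by their profinite completions. The best previous results are these.

- The answer is yes for $n=2$ (Bridson–Reid–Wilton [BRW]) and for groups with nontrivial centre (Bridson–Piwek [BP]). None of these groups is hyperbolic.
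- The answer is no in general (Nyberg-Brodda [NB]). The counterexamples contain $\mathbb Z^2$.
- Hughes and Kudlinska [HK] showed that hyperbolicity is a profinite invariant among free-by-cyclic groups. They also showed that a group with irreducible monodromy and $b_1=1$ is determined up to finite ambiguity among groups with irreducible monodromy.
- Andrew, Hillen, Lyman and Pfaff [AHLP] proved rigidity for one hyperbolic example.

For finite-volume hyperbolic 3-manifold groups, Liu [L2] proved rigidity up to finite ambiguity and Xu [X] removed the ambiguity; see also Hanany [Ha] and Hou [Ho]. Those results rely on surface fibres, which hyperbolic free-by-cyclic groups do not have.

We settle the hyperbolic case, with no assumption on irreducibility or Betti numbers.

**Theorem A.** *Let $G,H$ be torsion-free, hyperbolic and virtually free-by-cyclic. Every isomorphism $\Phi:\widehat G\to\widehat H$ is a limit of completions of isomorphisms $G\to H$. In particular $G\cong H$. If $G$ does not split over $\mathbb Z$, then $\Phi$ is the completion of an isomorphism, composed with an inner automorphism of $\widehat H$.*

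**Corollary B.**
1. *A free-by-cyclic group with the same finite quotients as a hyperbolic free-by-cyclic group $G$ is isomorphic to $G$.*
2. *Let $\phi,\psi\in\mathrm{Out}(F_n)$ with $\phi$ atoroidal. If they are conjugate in $\mathrm{Out}(\widehat{F_n})$, they are conjugate in $\mathrm{Out}(F_n)$.*

The groups in Theorem A are virtually compact special [HaW, A2]. The following result therefore applies to them.

**Theorem C.** *Let $H$ be torsion-free, hyperbolic and virtually compact special. If every element of a subsemigroup $S\subset\widehat H$ is conjugate into $H$, then a single element of $\widehat H$ conjugates $S$ into $H$.*

**Method.** Ueki [U] compares twisted Alexander polynomials in a completed group ring in which the discrete lattice is unspecified, and reads off their zeros $p$-adically. In §4 we do this in several variables and at all primes at once. In §5 we deduce that whole semigroups of periodic orbits of $G$ consist of elements conjugate into $H$. The use of twisted torsion to compare periodic orbits comes from Liu [L2]. Theorem C and train tracks then give an action of $G$ on a tree built from $H$ (§6), and Dehn twists finish the proof (§7).

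## 2. A forest associated with $\widehat H$

In §§2–3, $H$ is as in Theorem C, and bars denote closures in $\widehat H$. We often use that $\widehat{\mathbb Z}/\mathbb Z$ is torsion-free.

Call an element of $\widehat H$ *discrete* if it is conjugate into $H$. If $K\le H$ has finite index, then $\widehat H=\overline KH$. So a discrete element of $\overline K$ is $\overline K$-conjugate into $K$.

We use four known facts.

**(F1)** $H$ is virtually a word-quasiconvex subgroup of a finitely generated right-angled Coxeter group. Quasiconvex subgroups of $H$ are virtual retracts [HW].

**(F2)** A product of finitely many quasiconvex subgroups is closed in the profinite topology of $H$ [M].

**(F3)** Let $C,C'\le H$ be maximal cyclic, and suppose $\overline C\cap u\overline{C'}u^{-1}\ne1$. Then $u\in\overline Ch$ for some $h\in H$ with $hC'h^{-1}=C$. This is profinite malnormality [WZ, §3]. In particular $H$ is conjugacy separable.

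**(F4)** Fix finitely many maximal cyclic subgroups $C_i=\langle c_i\rangle$ and a finite set $\Omega\subset H$. Consider words $c_{i_1}^{m_1}h_1c_{i_2}^{m_2}h_2\cdots$ with $h_j\in\Omega$ and $C_{i_j}\ne h_jC_{i_{j+1}}h_j^{-1}$. If all $|m_j|$ are large enough, these words are uniform quasigeodesics [O, §2].

**Lemma 2.1.** *Let $P_1,\dots,P_k\le H$ be quasiconvex and let $h\in H$. Every solution of $p_1\cdots p_k=h$ in $\prod\overline{P_i}$ is a limit of solutions in $\prod P_i$.*

*Proof.* Let $K\lhd H$ have finite index, put $Q_i=P_i\cap K$, and choose $q_i\in P_i$ with $p_i\in q_i\overline{Q_i}$. Then $h$ lies in the closure of $q_1Q_1\cdots q_kQ_k$. This set is a translate of a product of quasiconvex subgroups, so it contains $h$ by (F2). ∎

Define a bipartite graph $\mathcal F$ on which $\widehat H$ acts. Its vertices are the *sheets* $uH\in\widehat H/H$ and the *procyclic vertices*, namely the subgroups $u\overline Cu^{-1}$ with $C\le H$ maximal cyclic. Join $uH$ to $u\overline Cu^{-1}$.

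By (F3), distinct procyclic vertices intersect trivially, and each is its own stabilizer. The sheets adjacent to $\overline C=\overline{\langle c\rangle}$ are the $c^\lambda H$ with $\lambda\in\widehat{\mathbb Z}/\mathbb Z$.

Thus an element $x\ne1$ that fixes some vertex lies in a unique procyclic vertex $D_x$, and its other fixed vertices are adjacent to $D_x$. If $x$ is discrete, the sheets fixed by any nonzero power of $x$ are exactly those adjacent to $D_x$.

**Lemma 2.2.** *$\mathcal F$ is a forest.*

*Proof.* A non-backtracking path from the sheet $H$ visits sheets $c_1^{\lambda_1}\cdots c_i^{\lambda_i}H$, where $\lambda_i\notin\mathbb Z$ and $C_i\ne C_{i+1}$. A circuit would give $c_1^{\lambda_1}\cdots c_k^{\lambda_k}=h\in H$. By Lemma 2.1, there are integer solutions of this equation converging to $(\lambda_i)$. All their entries tend to infinity in absolute value, contradicting (F4). ∎

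Call $x\in\widehat H$ *rational* if the following holds. For every finite-index $K\le H$ with $x\in\overline K$ and all homomorphisms $\eta_1,\eta_2:K\to\mathbb Z$, the values $\eta_1(x),\eta_2(x)\in\widehat{\mathbb Z}$ are linearly dependent over $\mathbb Z$. This property is invariant under conjugation, and discrete elements have it.

**Lemma 2.3.** *A rational element $x\ne1$ preserves at most one component of $\mathcal F$.*

*Proof.* The fixed vertices of $x$ lie in one component, so it suffices to show that $x$ acts hyperbolically on no component. Suppose it does, and conjugate so that its axis contains the sheet $H$. Then
$$x=c_1^{\lambda_1}\cdots c_k^{\lambda_k}h,\qquad h\in H,\quad\lambda_i\notin\mathbb Z,\quad C_i\ne C_{i+1},\quad C_k\ne hC_1h^{-1}.$$
Choose $N$ and write $\lambda_i=n_i+N\nu_i$ with $0<n_i<N$ and $\nu_i\in\widehat{\mathbb Z}\setminus\mathbb Z$. Since $\lambda_i\notin\mathbb Z$, we can make all $n_i$ and $N-n_i$ as large as we like.

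Form a graph $\Theta$ with vertices $o_i,t_i$, indexed modulo $k$. It has edges $e_i,e_i':o_i\to t_i$ labelled $c_i^{n_i}$ and $c_i^{n_i-N}$. It also has edges $d_i:t_i\to o_{i+1}$, labelled $1$ for $i<k$ and $h$ for $i=k$. By (F4), the labels embed $\pi_1(\Theta,o_1)$ as a quasiconvex subgroup $P\le H$.

The element $x$ is the label of the profinite loop $\prod_i(e_i\bar e_i')^{\nu_i}e_id_i$, so $x\in\overline P$. The signed counts of $d_1$ and $e_1'$ are homomorphisms $P\to\mathbb Z$, and they extend to a finite-index subgroup by (F1). Their values on $x$ are $1$ and $-\nu_1$. These are independent, a contradiction. ∎

## 3. Proof of Theorem C

It suffices to show that any two nontrivial $x,y\in S$ fix a common sheet. The vertices $D_s$ for $s\in S\setminus\{1\}$ are then pairwise at distance at most two in a forest, so they have a common neighbour. Note that **this sheet is unique if $S$ is noncommutative**.

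We may replace $x,y$ by positive powers and $H$ by a finite-index subgroup. So assume that $H$ is quasiconvex in a right-angled Coxeter group $(W,\Sigma)$, and that $H\le[W,W]$. Write $x=u_1au_1^{-1}$ and $y=u_2bu_2^{-1}$ with $a,b\in H$.

**Step 1: a length inequality.** Let $v\in\Sigma$ occur in a shortest $W$-conjugate of $a$. Put $W_1=\langle\Sigma\setminus\{v\}\rangle$, and let $W_0$ be generated by the elements of $\Sigma\setminus\{v\}$ that commute with $v$. Then
$$W=W_1*_{W_0}(W_0\times\langle v\rangle).$$
Erase the valence-two vertices of the second type from the Bass–Serre tree, leaving the vertex set $W/W_1$. The group $H$ acts on this tree without inversions.

An element $h\in H$ of translation length $\ell(h)=k>0$ is $W$-conjugate to $vg_1\cdots vg_k$ with $g_i\in W_1\setminus W_0$. By the choice of $v$, we have $\ell(a)>0$. Let $T$ be the minimal $H$-invariant subtree. It is cocompact. Its stabilizers are intersections of $H$ with parabolic subgroups, so they are quasiconvex.

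We compute $\ell$ by bending the Tits representation, in the manner of Shalen's representations of amalgams. Let $\xi,t$ be indeterminates. On $\mathbb Z[\xi,t]^\Sigma$, define $B(e_s,e_{s'})$ to be $1$ if $s=s'$, $0$ if $s\ne s'$ commute, and $-\xi$ otherwise. Put $\omega(z)=B(e_v,z)-z_v$, where $z_v$ is the $e_v$-coordinate of $z$, and set
$$\rho(s)z=z-2B(e_s,z)e_s\quad(s\ne v),\qquad \rho(v)z=z-2\big(z_v+t\,\omega(z)\big)e_v.$$
These reflections satisfy the relations of $W$. The coefficient of $t^k$ in $\operatorname{tr}\rho(vg_1\cdots vg_k)$ is
$$(-2)^k\prod_i\big(B(e_v,\rho(g_i)e_v)-1\big).$$
Suppose a factor vanishes. Since $B$ is positive definite for small real $\xi$, we get $\rho(g_i)e_v=e_v$ identically in $\xi$. At $\xi=t=1$ we have the faithful Tits representation, so $g_i$ commutes with $v$. This contradicts $g_i\notin W_0$. Hence $\deg_t\operatorname{tr}\rho(h)=\ell(h)$ whenever $\ell(h)>0$.

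Embed $\mathbb Z[\xi,t]$ in the ring $\mathbb Z_2$ of 2-adic integers, so that $\rho$ extends to $\widehat H$. If $x^ny^n$ is conjugate to $h_n\in H$, then
$$\operatorname{tr}\rho(h_n)=\operatorname{tr}\big(\rho(a)^nU\rho(b)^nU^{-1}\big),\qquad U=\rho(u_1^{-1}u_2).$$
The entries of $\rho(a)^n$ have $t$-degree at most $n\ell(a)+O(1)$, and similarly for $b$. Expand the trace and apply a $\mathbb Q(\xi,t)$-linear retraction $\mathbb Q_2\to\mathbb Q(\xi,t)$. This gives a constant $C=C(x,y)\ge0$ such that
$$\ell(h_n)\le n\ell(a)+n\ell(b)+C\qquad(n\ge1).\tag{1}$$

**Step 2: axes in the completed tree.** Let $\widehat T=\varprojlim K\backslash T$, over finite-index $K\lhd H$. It contains $T$, and the stabilizer in $\widehat H$ of an edge $e\subset T$ is $\overline{H_e}$.

Every finite connected cover of the graph $K\backslash T$ has the form $K'\backslash T$. This has two consequences.

- As an abstract graph, $\widehat T$ is a forest. A circuit would embed in some $K\backslash T$ and fail to lift to some double cover.
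- Let $g\mapsto[g]_K$ be the natural map $\overline K\to H_1(K\backslash T;\widehat{\mathbb Z})$. Any finite path in $\widehat T$ from a vertex $p$ to $gp$ projects to a loop of class $[g]_K$. This is checked in the finite homology covers.

Let $c\in H$ be hyperbolic on $T$ with axis $\gamma_c$. Applying (F2) to the products $\langle c\rangle H_e$ shows that, for all sufficiently deep $K$, the image of $\gamma_c$ in $K\backslash T$ crosses no edge in both directions.

For $z=ucu^{-1}$, put $A_z=u\overline{\langle c\rangle}\gamma_c$. This is a compact union of $z$-invariant lines. For deep $K$ and $z^n\in\overline K$ with $n>0$, we conclude:

$(*)$ *The cycle $[z^n]_K$ is integral, has $\ell^1$-norm $n\ell(c)$, and has support the image of $A_z$.*

Moreover, every line $\gamma\subset\widehat T$ along which $z$ translates has the form $uc^\nu\gamma_c$. Indeed, by $(*)$ and the second consequence above, the image of $\gamma$ contains that of $A_z$ in all deep quotients. So the compact set $\overline{\langle z\rangle}\gamma$ contains $A_z$. Hence $\gamma$ meets some $uc^\nu\gamma_c$, and two axes of $z$ in one tree coincide.

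**Step 3: $x$ and $y$ preserve a common component of $\widehat T$.** Passing to powers, assume that $x,y\in\overline{K_0}$ for some $K_0$ with $[x]_{K_0}\ne0$. A discrete element with nonzero class is conjugate to a hyperbolic element. If $b$ is elliptic, then $[y]_{K_0}=0$, and we replace $y$ by $xy$. So we may assume that $a$ and $b$ are both hyperbolic.

Take $K$ deep and $n>0$ with $x^n,y^n\in\overline K$. Choose $h_n\in K$ to be $\overline K$-conjugate to $x^ny^n$. It gives a loop in $K\backslash T$ of length $\ell(h_n)$ and class $[x^n]_K+[y^n]_K$.

Suppose the images of $A_x$ and $A_y$ are disjoint. By $(*)$, the loop visits both and spends at least $n\ell(a)+n\ell(b)$ steps in them. By (1), their distance is at most $C$.

This bound is independent of $K$. By compactness, a finite path in $\widehat T$ joins $A_x$ to $A_y$. Its component $T'$ contains an $x$-invariant line and a $y$-invariant line, so both elements preserve $T'$.

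**Step 4: a common sheet.** By Step 2, we can adjust $u_1$ so that the axis of $x$ in $T'$ is $u_1\gamma_a$. Let $x^\pm$ be its ends, and choose $j\in\{1,2\}$ with $y^jx^+\ne x^-$. Put $z=x^Ny^j$.

The choice of $j$ bounds the cancellation between successive $z$-translates of a segment $[p,x^Np]$ of the axis. So for large $N$, the element $z$ is hyperbolic on $T'$, and its axis overlaps that of $x$ in length $N\ell(a)-O(1)$ or more. Also $[z]_{K_0}\ne0$ for large $N$. Since $z$ is discrete, Step 2 lets us write $z=u_3cu_3^{-1}$ with $c\in H$ and with axis $u_3\gamma_c$.

Fix an edge $e\subset\gamma_a$. Only finitely many double cosets $H_egH_e$ have $H_e\cap gH_eg^{-1}\ne1$ [GMRS]. The elements $a^m$ with $m>0$ lie in distinct double cosets, so $H_e\cap H_{a^me}=1$ for some $m$.

For large $N$, the element $w=u_3^{-1}u_1$ therefore carries two edges $e_1,e_2\subset T$ with $H_{e_1}\cap H_{e_2}=1$ into $T$. Write $w=g_1p_1=g_2p_2$ with $g_i\in H$ and $p_i\in\overline{H_{e_i}}$. The equation $p_1p_2^{-1}=g_1^{-1}g_2$ has at most one solution in $H_{e_1}\times H_{e_2}$. Lemma 2.1 now gives $w\in H$.

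Thus $u_1H=u_3H$ is fixed by $x$ and $z$. It is therefore fixed by $y^j$, and so by $y$. ∎

## 4. The arithmetic comparison

Let $\Lambda=\widehat{\mathbb Z}^d$ contain subgroups $A,B\cong\mathbb Z^d$ with $\widehat A=\Lambda=\widehat B$. Put $V=A\cap B$, which is a direct summand of both. We write $x^a$ for monomials in the group rings.

A *place* is a prime $p$ together with an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. At a given place, put $X=\mathrm{Hom}(A,\overline{\mathbb Z}_p^\times)$. Each $\chi\in X$ takes values in a finite extension of $\mathbb Q_p$, so it extends continuously to $\Lambda$.

Choose a basis of $A$, with corresponding coordinates $x_j$ on $X$. Let $\lambda_j(b)\in\mathbb Z_p$ be the $p$-components of the coordinates of $b\in\Lambda$. Near $\chi_0\in X$ we have
$$\chi(b)=\chi_0(b)\prod_j\big(x_j(\chi)/x_j(\chi_0)\big)^{\lambda_j(b)}.\tag{2}$$
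In particular, restriction is a homeomorphism from $X$ to $\mathrm{Hom}(B,\overline{\mathbb Z}_p^\times)$.

The first lemma is a standard argument of "support problem" type.

**Lemma 4.1.** *Let $k$ be a number field, let $\Gamma\le k^\times$ be finitely generated, and let $\epsilon_1,\dots,\epsilon_r\in\widehat\Gamma$. Suppose that at almost every prime of $k$, some $\epsilon_i$ reduces to $1$. Then some $\epsilon_i$ has finite order.*

*Proof.* Suppose not. Taking powers, we may assume that $\Gamma$ is free abelian. Choose $\eta:\Gamma\to\mathbb Z$ with $\eta(\epsilon_i)\ne0$ for all $i$.

By Kummer theory [PS], there is an $N$ such that, for every $n$, the index of $\mathrm{Gal}\big(k(\mu_n,\Gamma^{1/n})/k(\mu_n)\big)$ in $\mathrm{Hom}(\Gamma,\mu_n)$ divides $N$. Choose $n$ with all $N\eta(\epsilon_i)\not\equiv0\pmod n$. By Chebotarev's theorem, infinitely many primes of $k(\mu_n)$ have $n$-th power residue symbol $\zeta_n^{N\eta}$ on $\Gamma$. No $\epsilon_i$ reduces to $1$ at such a prime. ∎

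**Proposition 4.2.** *Let $\tau=P/Q$ and $\tau'=P'/Q'$, with nonzero $P,Q\in\overline{\mathbb Q}[A]$ and $P',Q'\in\overline{\mathbb Q}[B]$. Suppose that $|\tau(\chi)|_p=|\tau'(\chi)|_p$ at every place, for all $\chi\in X$ at which none of $P,Q,P',Q'$ vanishes.*

*(a) Each irreducible $q\in\overline{\mathbb Q}[V]$ has the same multiplicity in $\tau$ and $\tau'$.*

*(b) Let an irreducible $q\in\overline{\mathbb Q}[A]$ have nonzero multiplicity in $\tau$. Up to a unit, either $q\in\overline{\mathbb Q}[V]$, or $q=x^a-\zeta$, where $\zeta$ is a root of unity and $a\in\widehat{\mathbb Z}b$ for some $b\in B$.*

*Proof.* Let $Z$ be the hypersurface $q=0$. It meets $X$ for almost all $p$. We use that a nonempty Zariski open subset of an irreducible variety over $\overline{\mathbb Q}_p$ is $p$-adically dense.

(a) The set $Z\cap X$ is the same whether it is defined using $A$ or $B$. By density, it contains a point at which no other irreducible factor of $PQ$ or $P'Q'$ vanishes. Comparing $|\tau|_p$ and $|\tau'|_p$ near that point proves (a).

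(b) Put $R=P'Q'=\sum r_bx^b$. Near a general point of $Z\cap X$, the value $|\tau|_p$ tends to $0$ or $\infty$. By continuity,
$$R(\chi)=0\quad\text{for all }\chi\in Z\cap X.\tag{3}$$

*Case 1: some nontrivial monomial is constant on $Z$.* Then $q=x^a-c$ up to a unit, with $a$ primitive. We can multiply $\chi$ in (3) by any finite-order character of $\Lambda/\widehat{\mathbb Z}a$. By independence of characters, $\sum r_b\chi(b)$ vanishes separately over each coset of $\widehat{\mathbb Z}a$.

Hence $B\cap\widehat{\mathbb Z}a\ne0$. This subgroup is a direct summand of $B$, so it contains a primitive element $b=\mu a$. Primitivity forces $\mu\in\widehat{\mathbb Z}^\times$, and so $B\cap\widehat{\mathbb Z}a=\mathbb Zb$.

It follows that $\chi(b)=c^\mu$ is always one of the nonzero roots $c_i$ of a fixed polynomial. Put $\Gamma=\langle c,c_1,c_2,\dots\rangle$. By Lemma 4.1, some $c^\mu c_i^{-1}$ has finite order in $\widehat\Gamma$. If $c$ is not a root of unity, apply a homomorphism $\Gamma\to\mathbb Z$ that is nonzero on $c$. This gives $\mu\in\mathbb Z$, so $\mu=\pm1$ and $a\in V$.

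*Case 2: no nontrivial monomial is constant on $Z$.* Write $R=\sum_iR_ix^{b_i}$ with $0\ne R_i\in\overline{\mathbb Q}[V]$ and the $b_i$ distinct modulo $V$. If $q$ divides some $R_i$, we are done. Suppose it divides none.

Choose a smooth point $z\in Z(\overline{\mathbb Q})$ such that all $R_i(z)\ne0$ and $z:A\to\overline{\mathbb Q}^\times$ is injective. Such a point exists. On a general curve in $Z$, no nontrivial monomial is constant, so the points of that curve with multiplicatively dependent coordinates have bounded height [BMZ, Theorem 1].

For almost all $p$, we have $z\in X$ at every place above $p$. Fix such a place, and let $K=\overline{\mathbb Q}_p(Z)$. By (2), the germ $e_b:\chi\mapsto\chi(b)$ on $Z$ at $z$ is analytic, and
$$de_b/e_b=\sum_j\lambda_j(b)\,dx_j/x_j.$$
Nonzero germs with logarithmic derivatives in $K$ and pairwise ratios outside $K$ are linearly independent over $K$. This is the Kolchin–Ostrowski argument: divide a shortest relation by one of its terms and differentiate. So the identity $\sum R_ie_{b_i}=0$ has a vanishing subsum in which all ratios $e_{b_i-b_j}$ lie in $K$.

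Suppose $e_b\in K$. Taking residues along the prime divisors $D$ of a normal projective model of $Z$ gives
$$\sum_j\lambda_j(b)\operatorname{ord}_D(x_j)\in\mathbb Z.$$
The vectors $(\operatorname{ord}_Dx_j)_j$ span $\mathbb Q^d$, because no nontrivial monomial is constant. So all $\lambda_j(b)$ are rational. For some $n>0$ and $a\in A$, the element $nb-a$ then has zero $p$-component, and $z(nb-a)$ is a root of unity. Thus $z(b)$ lies in the division group $\Gamma'\le\overline{\mathbb Q}^\times$ of $z(A)$. This group has finite rank and does not depend on the place.

Evaluate our subsum at $z$, pass to a minimal vanishing subsum, and divide by one term. We obtain a solution in $\Gamma'$ of one of finitely many equations $\sum\kappa_iw_i=1$, with no vanishing subsum. There are only finitely many such solutions [ESS]. Hence there is a finite set $\Omega\subset\overline{\mathbb Q}^\times$ such that, at each place considered, $z(b_i-b_j)\in\Omega$ for some $i\ne j$.

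Put $\Gamma=\langle z(A),\Omega\rangle$ and extend $z$ to $\hat z:\Lambda\to\widehat\Gamma$. By Lemma 4.1, $\hat z(b_i-b_j)\omega^{-1}$ has finite order for some $i\ne j$ and $\omega\in\Omega$. Since $z$ is injective, there is $\eta:\Gamma\to A$ with $\eta z=n\cdot\mathrm{id}$ and $n>0$. Applying $\eta$ gives $n(b_i-b_j)\in A$. So $b_i-b_j\in A\cap B=V$, a contradiction. ∎

## 5. Periodic orbits

Let $G$ be hyperbolic and free-by-cyclic. Fix a *fibration* $\alpha:G\twoheadrightarrow\mathbb Z$, meaning an epimorphism with finitely generated free kernel $F$. Represent the monodromy by a self-map $f$ of a finite graph $Y$, sending vertices to vertices and edges to edge paths.

Let $\widetilde M$ be the universal cover of the mapping torus of $f$. It contains horizontal trees $\widetilde Y_j$ for $j\in\mathbb Z$, with $g\widetilde Y_j=\widetilde Y_{j+\alpha(g)}$. The time-one map $\varphi:\widetilde Y_j\to\widetilde Y_{j+1}$ commutes with $G$.

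If $\alpha(g)=m>0$, then $f_g=g^{-1}\varphi^m|_{\widetilde Y_0}$ is a lift of $f^m$ inducing the automorphism $w\mapsto g^{-1}wg$ of $F$. The centralizer of $g$ is cyclic and meets $F$ trivially. Let $\operatorname{per}(g)>0$ generate its image under $\alpha$.

Since the fixed subgroup is trivial, each fixed point of $f_g$ in $\partial F$ is attracting or repelling. On a ray to such a point, $f_g$ moves all distant vertices forwards in the first case and backwards in the second [GJLL, Proposition I.1].

Call $g$ *expanding* if $\alpha(g)>0$ and $f_g$ has at least two attracting fixed points. This property is preserved by conjugation, by positive powers, and by passing to finite-index subgroups containing $g$.

Choose lifts to $\widetilde Y_0$ of the $N$ cells of $Y$. Then $\varphi$ acts on horizontal $k$-chains by a matrix $M_k$ with entries in $\mathbb Z[\alpha^{-1}(1)]$. For $\alpha(g)=m>0$, let $I(g)$ be the total coefficient of the conjugacy class of $g$ in $\operatorname{tr}M_0^m-\operatorname{tr}M_1^m$. For each $m$, only finitely many classes have $I(g)\ne0$.

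**Lemma 5.1.** *If $g$ is expanding, then $I(g)\le-\operatorname{per}(g)$.*

*Proof.* The class of $g$ is a union of $\operatorname{per}(g)$ classes under $F$-conjugation. For a chosen cell $e$ and $w\in F$, the coefficient of $we$ in $f_g(we)$ equals the coefficient of $w^{-1}gw$ in the corresponding diagonal entry of $M_k^m$. So the $F$-class of $g$ contributes the finite sum
$$i(g)=\operatorname{tr}(f_g|C_0\widetilde Y_0)-\operatorname{tr}(f_g|C_1\widetilde Y_0).$$
From each non-fixed vertex $v$, draw an arrow along the first edge of $[v,f_gv]$. The coefficient of an edge $e$ in $f_g(e)$ is $1$ minus the number of arrows on $e$. Summing over a large ball, $i(g)$ is $1$ minus the number of arrows leaving the ball. Two attracting points give two such arrows, so $i(g)\le-1$. ∎

Put $A=H_1(G)/\mathrm{torsion}$, and write $[g]$ for the class of $g$ in $A$. Let $\sigma$ be a representation of $G$ over $\overline{\mathbb Q}$ with finite image. Apply $g\mapsto\sigma(g)x^{[g]}$ to $M_k$ to obtain $M_k^\sigma$. The twisted torsion is
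$$\tau_G^\sigma=\frac{\det(1-M_1^\sigma)}{\det(1-M_0^\sigma)},\qquad\text{and}\qquad\log\tau_G^\sigma=\sum_{(g)}\frac{I(g)}{\alpha(g)}\operatorname{tr}\sigma(g)\,x^{[g]}.\tag{4}$$
The sum is over conjugacy classes with $\alpha(g)>0$.

Let $H$ be a second hyperbolic free-by-cyclic group, with fibration $\beta$, and identify $\widehat G=\widehat H=\Pi$. Put $B=H_1(H)/\mathrm{torsion}$ and $V=A\cap B$, as in §4. Call $\alpha$ and $\beta$ *compatible* if $\alpha|_V$ is a positive multiple of $\beta|_V$.

**Proposition 5.2.** *(a) Every expanding element of $G$ is rational in $\widehat H$.*

*(b) If $\alpha$ and $\beta$ are compatible, then every noncommutative semigroup $S\subset G$ of expanding elements is conjugate into $H$.*

*Proof.* **Factoring the torsion.** Regard $\sigma$ as a representation of $\Pi$, and fix a place and $\chi\in X$. The representation $\sigma\otimes\chi$ preserves a lattice $\mathcal L$ over the integers of a $p$-adic field. The chain complex of $\widetilde M$ is the mapping cone of $1-\varphi$. So, if both determinants are nonzero at $\chi$, the valuation of $\tau_G^\sigma(\chi)$ is
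$$\operatorname{length}H_1(G;\mathcal L)-\operatorname{length}H_0(G;\mathcal L).$$
For $i\le1$ we have $H_i(G;\mathcal L)=\varprojlim H_i(\Pi;\mathcal L/p^n\mathcal L)$, and likewise for $H$. Thus Proposition 4.2 applies to $\tau_G^\sigma$ and $\tau_H^\sigma$, in either order.

Normalize each irreducible factor to be $1$ plus terms of positive $\alpha$-degree. Then
$$\tau_G^\sigma=\tau_V^\sigma\prod_j(1-\zeta_jx^{a_j})^{m_j},\qquad\sum_j|m_j|\alpha(a_j)\le N\dim\sigma.\tag{5}$$
Here $\tau_V^\sigma$ collects the factors in $\overline{\mathbb Q}[V]$, and the $\zeta_j$ are roots of unity. Each $a_j\notin V$ is a $\widehat{\mathbb Z}$-multiple of an element of $B$. The inequality comes from the degrees of the two determinants.

**Part (a).** Finitely many pairwise nonconjugate elements of $\Pi$ remain nonconjugate in some finite quotient. Their traces are therefore linearly independent functions of $\sigma$. By conjugacy separability and Lemma 5.1, if $g$ is expanding, then $x^{[g]}$ occurs in (4) for some $\sigma$.

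By (5), $[g]\in\widehat{\mathbb Z}b$ for some $b\in B$. So any two homomorphisms $H\to\mathbb Z$ take $\mathbb Z$-dependent values on $g$. Applying this to each pair $(G\cap\overline K,K)$ with $g\in\overline K$ proves (a).

**Orbits outside $V$ are short.** By (4) and (5), for every $a\in A\setminus V$ with $\alpha(a)>0$,
$$\Big|\sum_{(g):\,[g]=a}I(g)\operatorname{tr}\sigma(g)\Big|\le N\dim\sigma.\tag{6}$$
We claim that an expanding $g$ with $[g]\notin V$ has $\operatorname{per}(g)\le N$. This plays the role of Liu's virtual spectral radius theorem [L1].

Choose a finite generating set of $G$ inside $\alpha^{-1}(1)$ that contains all group elements occurring in $M_0$ and $M_1$. Then $|w|\ge|\alpha(w)|$ for all $w$. Every class with $I\ne0$ has a representative for which equality holds.

Let $c$ generate the centralizer of $g$, with $\alpha(c)=\operatorname{per}(g)$. Let $N_k$ be the normal closure of $c^k$. For sufficiently large and divisible $k$, the element $c^k$ is expanding, and two known facts hold.

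- $G/N_k$ is virtually special, hence residually finite. This is Wise's malnormal special quotient theorem [W, AGM].
- For each $1\ne w\in N_k$, some conjugate $r$ of $c^{\pm k}$ satisfies $|rw|\le|w|-\frac23|c^k|$. This is Greendlinger's lemma over hyperbolic groups [O, Lemmas 4.1 and 6.6].

Applying the second fact twice shows that a nontrivial $w\in N_k$ with $|w|\le|c^k|$ is conjugate to $c^{\pm k}$. So among the finitely many classes with $I\ne0$ and homology class $[c^k]$, only that of $c^k$ lies in $N_k$. By the first fact, some finite quotient kills this class and none of the others.

For the regular representation of that quotient, (6) reads $|I(c^k)|\le N$. Lemma 5.1 now proves the claim.

The stable word length of $c$ is $\alpha(c)\le N$, and a hyperbolic group has finitely many conjugacy classes of bounded stable length. Hence the expanding elements with class outside $V$ lie in conjugates of finitely many cyclic subgroups.

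**The classes of $S$ lie in $V$.** Suppose $s\in S$ has $[s]\notin V$. Choose $s'\in S$ not commuting with $s$. After passing to powers, $s$ and $s'$ freely generate a quasiconvex subgroup. By (F1), some finite-index $K\le G$ contains both and has a homomorphism to $\mathbb Z^2$ sending $s^js'$ to $(j,1)$.

For all but at most one $j>0$, we have $[s^js']\notin V$. These elements therefore lie in $K$-conjugates of finitely many cyclic subgroups of $K$. Their images $(j,1)$ then lie on finitely many lines through the origin, which is absurd.

**Part (b).** By Proposition 4.2(a) and compatibility, $G$ and $H$ have the same normalized factor $\tau_V^\sigma$. So the terms of (4) with exponent in $V$ agree for the two groups.

For $s\in S$, compare the coefficients of $x^{[s]}$ as $\sigma$ varies. Since $I(s)\ne0$, independence of traces and conjugacy separability of $G$ show that $s$ is conjugate in $\Pi$ to an element of $H$. Theorem C finishes the proof. ∎

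**Lemma 5.3.** *After passing to corresponding finite-index subgroups, $G$ and $H$ have compatible fibrations. Compatibility persists in further finite-index subgroups.*

*Proof.* For corresponding subgroups $G',H'$, the lattice $V'=A'\cap B'$ maps into $V$. This proves the last assertion.

We may assume that $H$ is RFRS [A1]. Extend $\alpha|_V$ to $\beta_0:B\to\mathbb Z$. The $L^2$-Betti numbers of the mapping torus $H$ vanish. Kielak's theorem [K, Theorem 5.2], together with Sikorav's criterion, therefore gives a finite-index subgroup $H'$ on which $\beta_0$ is a limit of nonzero rational classes $\beta_j$ with finitely generated kernel.

Choose a retraction $\pi:A'\to V'$, and put $\alpha_j=\alpha+(\beta_j-\beta_0)\pi$ on $G'$. Then $\alpha_j=\beta_j$ on $V'$, and $\alpha_j\to\alpha$. For large $j$, the kernel of $\alpha_j$ is finitely generated, since this is an open condition [BNS].

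Both kernels are finitely presented by coherence [FH1]. They are normal of infinite index in groups of cohomological dimension two, so they are free [Bi]. Rescaling $\alpha_j$ and $\beta_j$ gives compatible fibrations. ∎

## 6. An invariant component

Let $G,H$ be as in Theorem A. Identify their completions by $\Phi$, and let $\mathcal F$ be the forest of $H$.

**Proposition 6.1.** *$G$ preserves a component of $\mathcal F$.*

*Proof.* Take corresponding finite-index subgroups $G',H'$ with compatible fibrations. By Proposition 5.2 and Lemma 2.3:

(i) An expanding element of $G'$ preserves at most one component of $\mathcal F$.

(ii) A noncommutative semigroup of expanding elements of $G'$ fixes a unique sheet.

After passing to a power of the monodromy of $G'$, we may take $f:Y\to Y$ to be a completely split relative train track map [FH2, Theorem 4.28]. There is an invariant filtration $Y^0\subset Y^1\subset\dots\subset Y$, in which we take $Y^0$ to be the vertex set. The set $E_r$ of edges added at stage $r$ has one of three types.

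- **Zero.** Here $f(E_r)\subset Y^{r-1}$.
- **NEG.** Here $E_r$ is one oriented edge $e$, and $f(e)=eu$ with $u$ a possibly trivial path in $Y^{r-1}$. The initial vertex of $e$ is principal. So a lift of $f$ that fixes a lift of this vertex has at least two non-repelling fixed points in $\partial F$ [FH2, §§3–4].
- **EG.** The transition matrix of $E_r$ is irreducible with spectral radius greater than $1$. For $e\in E_r$, tightening $f^m(e)$ cancels no edge of $E_r$. The tightened path $[f^m(e)]$ begins and ends in $E_r$ [BH, §5].

An *$r$-piece* is a component of the preimage in $\widetilde M$ of the mapping torus of $f|_{Y^r}$. We prove by induction on $r$:

> If the stabilizer in $G'$ of an $r$-piece is noncyclic, it preserves a component of $\mathcal F$.

The $0$-pieces have cyclic stabilizers. A zero stratum does not change the stabilizers, since its edges and squares collapse onto the lower pieces.

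In the other cases, let $U$ be an $r$-piece. Form the connected graph $\Delta$ whose vertices are the $(r-1)$-pieces in $U$ and whose edges are the horizontal lifts of $E_r$ in $U$. We may assume that $\Delta$ has an edge.

*The NEG case.* For each edge $e$ of $\Delta$, define $g_e$ by requiring that $\varphi(e)$ begin with $g_ee$. Then $\alpha(g_e)=1$, the element $g_e$ is expanding, and it stabilizes both endpoint pieces of $e$.

If a vertex of $\Delta$ has cyclic stabilizer, all edges at that vertex have the same $g_e$. If this holds at every vertex, then $\operatorname{Stab}(U)$ centralizes a single $g_e$ and is cyclic.

Otherwise, each noncyclic vertex stabilizer preserves a component, by induction. By (i), this is the only component preserved by $g_e$, for each incident edge $e$. Since $\Delta$ is connected, all these components coincide. So $\operatorname{Stab}(U)$ preserves that component.

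*The EG case.* For oriented horizontal lifts of $E_r$, write $e\to e'$ if $e'$ occurs in $[\varphi^me]$ for some $m>0$. This relation is transitive and $G'$-invariant. Hence
$$S_e=\{g\in G':e\to ge\}$$
is a semigroup. The elements $g$ for which $ge$ is neither the first nor the last edge of $[\varphi^{\alpha(g)}e]$ form an ideal $S_e^\circ$.

Every $g\in S_e^\circ$ is expanding. To see this, translate $e$ into $\widetilde Y_0$. The paths $[f_g^ke]$ are nested and grow in both directions, and the two ends of their union are attracting.

By exponential growth, $S_e^\circ$ contains two distinct elements with the same value of $\alpha$. They cannot commute, since centralizers are cyclic. By (ii), $S_e^\circ$ fixes a unique sheet $L(e)$. As $S_e^\circ$ is an ideal, $S_e$ fixes $L(e)$ too. The assignment $e\mapsto L(e)$ is equivariant and independent of orientation.

We claim that $e\to e'$ implies $L(e)=L(e')$. By irreducibility, $e'\to ge$ for some $g$; if the first return reverses orientation, go around twice. Then $g\in S_e$, and $sg\in S_e$ for every $s\in S_{e'}$. So $S_{e'}$ fixes $L(e)$, which proves the claim.

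Let $Z$ be the $(r-1)$-piece containing the initial vertex of $e$. Put $e_0=e$, and let $e_{j+1}$ be the first edge of $\varphi(e_j)$. All these edges start in $Z$, and $e_j=ge_i$ for some $i<j$ and $g\in G'$. The element $g\ne1$ stabilizes $Z$ and fixes $L(e_i)=L(e)$.

So each edge $e$ at $Z$ supplies a nontrivial discrete element of $\operatorname{Stab}(Z)$ fixing $L(e)$. If $\operatorname{Stab}(Z)$ is cyclic, any two of these elements have a common nontrivial power. If it is noncyclic, they preserve a common component by induction. In either case, Lemma 2.3 puts all these sheets $L(e)$ in one component. Connectedness of $\Delta$ completes the induction.

At the top stage we find that $G'$ preserves a component. Some stratum is not a zero stratum, so $G'$ contains an expanding element. The normal core of $G'$ in $G$ contains a positive power of it. By (i), this core preserves exactly one component, which is therefore $G$-invariant. ∎

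## 7. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** By Proposition 6.1, there is a minimal $G$-invariant subtree $\mathcal T\subset\mathcal F$. The set $E$ of its edge orbits is finite. If $\mathcal T$ is a single vertex, that vertex is a sheet, because $G$ is nonabelian.

Since $G$ is one-ended, every edge stabilizer of $\mathcal T$ is nontrivial. Let $D$ be a procyclic vertex of $\mathcal T$. Its stabilizer $G\cap D$ is abelian, hence infinite cyclic, and we choose generators $c_D$ equivariantly.

The group $D$ acts on its adjacent sheets as $\widehat{\mathbb Z}$ acts on $\widehat{\mathbb Z}/\mathbb Z$. A nonzero power of $c_D$ fixes one of these sheets, so $c_D$ corresponds to a nonzero integer. Consequently $c_D$ fixes all adjacent sheets, while $\overline{\langle c_D\rangle}$ permutes them transitively. In particular, distinct edges of $\mathcal T$ at $D$ lie in distinct $G$-orbits. Also, $E$ is empty if $G$ does not split over $\mathbb Z$.

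Fix a sheet $L_0=uH$ in $\mathcal T$. For $\mathbf n\in\widehat{\mathbb Z}^E$ and a path $L_0,D_1,L_1,\dots,D_k,L_k=gL_0$ in $\mathcal T$, put
$$\delta_{\mathbf n}(g)=y_1\cdots y_k\,g,\qquad y_i=c_{D_i}^{\,\mathbf n(D_i,L_i)-\mathbf n(D_i,L_{i-1})}.\tag{7}$$
Backtracking does not change this product. Concatenating paths shows that $\delta_{\mathbf n}:G\to\widehat G$ is a homomorphism.

For integral $\mathbf n$, this is the usual Dehn multitwist. It conjugates $c_{D_i}$ by $y_1\cdots y_{i-1}$, which gives $\delta_{\mathbf n}\delta_{\mathbf n'}=\delta_{\mathbf n+\mathbf n'}$. Since $\mathrm{Aut}(\widehat G)$ is profinite, the homomorphism $\mathbb Z^E\to\mathrm{Aut}(G)$ extends to $\widehat{\mathbb Z}^E\to\mathrm{Aut}(\widehat G)$. By continuity, the extension is given on $G$ by (7).

By transitivity, we can choose $\mathbf n$ so that, at each $D$, the sheet $c_D^{\mathbf n(D,L)}L$ is independent of the neighbour $L\in\mathcal T$. Then $y_iL_i=L_{i-1}$, so $\delta_{\mathbf n}(G)$ fixes $L_0$. Thus
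$$\theta(g)=u^{-1}\delta_{\mathbf n}(g)u$$
defines an embedding $G\to H$.

By symmetry, $H$ embeds in $G$. A one-ended torsion-free hyperbolic group is co-Hopfian [S]. So the composite $H\to G\to H$ is onto, and $\theta$ is an isomorphism. Restoring $\Phi$ to the notation, we have
$$\Phi=\operatorname{Inn}(u)\circ\widehat\theta\circ\delta_{-\mathbf n}.\tag{8}$$
Approximating $u$ by elements of $H$ and $\mathbf n$ by integer vectors exhibits $\Phi$ as a limit of isomorphisms $G\to H$. If $G$ does not split over $\mathbb Z$, the twist in (8) is trivial. ∎

**Proof of Corollary B.** Finitely generated groups with the same finite quotients have isomorphic completions. Hyperbolicity is a profinite invariant among free-by-cyclic groups [HK]. So part 1 follows from Theorem A.

For part 2, let $G,H$ be the mapping tori of $\phi,\psi$, with fibrations $\alpha,\beta$. A conjugacy in $\mathrm{Out}(\widehat{F_n})$ gives an isomorphism $\Phi:\widehat G\to\widehat H$ with $\widehat\beta\Phi=\widehat\alpha$. Both groups are hyperbolic, by [Br] and [HK]. By (8), the equation
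$$\widehat{\beta\theta}\circ\delta_{\mathbf m}=\widehat\alpha$$
has a solution $\mathbf m\in\widehat{\mathbb Z}^E$.

Evaluated on generators of $G$ using (7), this equation is a finite system of linear equations in $\mathbf m$ with integer coefficients. By Smith normal form, it has an integer solution. For that solution, $\theta\delta_{\mathbf m}:G\to H$ is an isomorphism carrying $\alpha$ to $\beta$. Its restriction to $F_n$ conjugates $\phi$ to $\psi$ in $\mathrm{Out}(F_n)$. ∎
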